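\documentclass[11pt, a4paper]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amsmath, amssymb, amsthm, enumerate, hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}{Claim}[theorem]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\W}{\mathcal{W}}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Lk}{Lk}

\title{Finitely Presented Subgroups of Hyperbolic $4$-Manifold Groups}
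\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that if a cubulated hyperbolic group has coherent hyperplane stabilisers, then all of its finitely presented subgroups are hyperbolic. A relative version shows that every finitely presented subgroup of an arithmetic lattice in $\Isom(\Hy^4)$ is hyperbolic relative to virtually abelian subgroups, and is hyperbolic if the lattice is cocompact. By a separate argument, every finitely presented discrete subgroup of $\Isom(\Hy^4)$ is of type $\mathrm{F}_\infty$. This settles the four-dimensional case of a question of Italiano, Martelli and Migliorini.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be a lattice in $\Isom(\Hy^n)$. When $n=3$ the group $\Gamma$ is \emph{coherent}, meaning that its finitely generated subgroups are finitely presented \cite{Scott}, and by geometrisation these subgroups are hyperbolic relative to virtually abelian subgroups. Coherence is lost when $n=4$ \cite{BM}, and indeed no arithmetic lattice in $\Isom(\Hy^4)$ is coherent \cite{Kap13, Agol}. In higher dimensions even the finitely presented subgroups can be wild. For $n=7,8$, Italiano, Martelli and Migliorini found finitely presented subgroups of $\mathrm{O}(n,1;\Z)$ with infinitely many cusps of maximal rank, and they raised the following question. Here a group is of type $\mathrm{F}_m$ if it has a classifying space with finite $m$-skeleton.

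\begin{question}\cite[Introduction]{IMM}\label{Q:IMM}
For $n=4,5,6$, can the fundamental group of a finite-volume hyperbolic $n$-manifold contain a finitely presented subgroup that is not of type $\mathrm{F}_{n-1}$?
\end{question}

In this paper we show that the answer is no for $n=4$. For arithmetic lattices we prove much more, namely that finitely presented subgroups have the same coarse geometry as in dimension three. The closest earlier result that we know of is due to Llosa Isenrich, Martelli and Py \cite{LIMP}: the kernel of a surjection from a lattice in $\Isom(\Hy^4)$ onto $\Z^k$, $k\geq 1$, is never finitely presented. That excludes the usual source of examples, but says nothing about other subgroups.

For cocompact lattices, this is an instance of the problem of deciding when finitely presented subgroups of hyperbolic groups are hyperbolic. Gersten proved that they are in cohomological dimension two \cite{Gersten}. Brady found a three-dimensional counterexample \cite{Brady}, and there are even counterexamples with finite classifying spaces \cite{IMM2}. Our main theorem is a positive result with no restriction on dimension.

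Throughout we fix a field $\Bbbk$ and write $\FP_2$ for $\FP_2(\Bbbk)$. Every finitely presented group is of type $\FP_2$, and every group of type $\FP_2$ is finitely generated.

\begin{definition}\label{def:toral}
We call a finitely generated group $\Gamma$ \emph{toral} if it is hyperbolic relative to a finite collection $\mathcal P$ of infinite, finitely generated, virtually abelian subgroups. We allow torsion, and we allow $\mathcal P=\emptyset$ and $\mathcal P=\{\Gamma\}$.

An action of such a group on a CAT(0) cube complex is \emph{cusped} if it is cocompact, the edge stabilisers are finite, and the infinite vertex stabilisers are exactly the conjugates of the members of $\mathcal P$.
\end{definition}

\begin{theorem}\label{thm:mainintro}
Let $\Gamma$ act on a CAT(0) cube complex with coherent hyperplane stabilisers, and let $H\leq\Gamma$ be of type $\FP_2$.
\begin{enumerate}[a.]
\item If $\Gamma$ is hyperbolic and the action is proper and cocompact, then $H$ is hyperbolic.
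\item If $\Gamma$ is toral and virtually torsion-free and the action is cusped, then $H$ is toral.
\end{enumerate}
\end{theorem}

Brady's group is cubulated, so the coherence hypothesis cannot be dropped. Our main application is the following.

\begin{corollary}\label{cor:arith}
Let $\Gamma$ be an arithmetic lattice in $\Isom(\Hy^4)$ and let $H\leq \Gamma$ be of type $\FP_2$. Then $H$ is toral, and $H$ is hyperbolic if $\Gamma$ is cocompact. In particular, $H$ is finitely presented, virtually has a finite classifying space, and has only finitely many cusps of rank at least two.
\end{corollary}

The dimension is optimal when $\Bbbk=\Q$, because closed arithmetic hyperbolic $5$-manifold groups of simplest type contain non-hyperbolic subgroups of type $\FP(\Q)$ \cite{Fisher, Kudlinska}. The statement about cusps should be compared with Kapovich's finitely generated free discrete subgroup of $\Isom(\Hy^4)$ with infinitely many cusps of rank one \cite{Kap95}. The method also covers many non-arithmetic examples.

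\begin{corollary}\label{cor:others}
Every subgroup of type $\FP_2$ is hyperbolic in each of the following groups.
\begin{enumerate}[(a)]
\item A cocompact lattice in $\Isom(\Hy^4)$ generated by reflections.
\item A hyperbolic group which is the fundamental group of a closed PL $4$-manifold with a non-positively curved cubical structure.
\item The fundamental group of a closed hyperbolic $4$-manifold $M$ with an embedded closed totally geodesic hypersurface $\Sigma$, possibly disconnected, such that the fundamental group of each component of $M\setminus\Sigma$ lies in a torsion-free arithmetic lattice of $\Isom(\Hy^4)$. This includes the closed hybrids of \cite{GPS}.
\end{enumerate}
\end{corollary}

Our starting point is an idea of Cohen \cite[Theorem~1.4 and Corollary~1.6]{Cohen}. A splitting of $\Gamma$ induces a splitting of $H$ whose edge groups may be infinitely generated. Cohen replaces it by its Dunwoody--Sageev resolution, controls the new edge groups through a local property of the old stabilisers, and inducts along a hierarchy. The local properties he uses are local quasi-convexity and local finite height. Both fail for closed hyperbolic $3$-manifold groups, because of virtual fibres. We use coherence instead, and make up for the loss by folding the resolution until its edge groups are undistorted and malnormal on \emph{one} side of each edge (Proposition~\ref{prop:key}). The subgroups along which we fold are supplied by a second inductive statement, proved together with the first.

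Hierarchies have been used before to improve finiteness properties, in \cite{JZL} and in Linton's appendix to \cite{FLS}. We also borrow hyperplane colourings from Agol \cite{Agol}, and the treatment of cusps by Dehn filling a cube complex from Einstein and Groves \cite{EG}.

For a general lattice no cubulation is known. In Section~\ref{sec:general} we use an $L^2$-homological argument of Jaikin-Zapirain and Linton \cite{JZL}, independent of the rest of the paper, to show that higher finiteness survives without one.

\begin{theorem}\label{thm:generalintro}
Every finitely presented discrete subgroup of $\Isom(\Hy^4)$ is of type $\mathrm F_\infty$. In particular, Question~\ref{Q:IMM} has a negative answer for $n=4$.
\end{theorem}

We do not address Question~\ref{Q:IMM} for $n=5,6$, and we do not know whether Corollary~\ref{cor:arith} holds for all lattices (Question~\ref{Q:last}).

\section{Preliminaries -- Relative Hyperbolicity and Cube Complexes}

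We use Bowditch's definition of relative hyperbolicity \cite{Bowditch}. A graph is \emph{fine} if each edge lies in finitely many circuits of each length. A group is hyperbolic relative to finitely many infinite, finitely generated subgroups if it acts on a connected fine hyperbolic graph, with finite edge stabilisers and finitely many orbits of edges, so that these subgroups represent the conjugacy classes of infinite vertex stabilisers. In that case the coned-off Cayley graph is such a graph, see \cite[Sections~3 and~5]{Hruska}.

A subgroup is \emph{undistorted} if it is finitely generated and quasi-isometrically embedded. A family of subgroups $J_1,\dots,J_r$ of $V$ is \emph{malnormal} if $vJ_iv^{-1}\cap J_j\neq 1$ implies that $i=j$ and $v\in J_i$. The following facts are standard.

\begin{lemma}\label{lem:toral}\leavevmode
\begin{enumerate}
\item \cite[Theorem~4.8]{BDM}, \cite[Corollary~2.41]{OsinMem} A group with a toral subgroup of finite index is toral. A toral group with no subgroup isomorphic to $\Z^2$ is hyperbolic.
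\item \cite[Corollary~1.14]{DrutuSapir}, \cite[Lemma~5.4]{OsinMem} If a finitely generated group is hyperbolic relative to finitely many toral subgroups, then it is toral and these subgroups are undistorted.
\item \cite[Theorems~1.2, 1.4 and~1.5]{Hruska} A subgroup of a toral group is undistorted if and only if it is relatively quasi-convex. Such subgroups are toral, and are closed under finite intersections.
\item \cite{OsinMem, Dahmani} Toral groups are finitely presented, and torsion-free toral groups have finite classifying spaces.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:peripheral}
Let $J_1,\dots,J_r$ be a malnormal family of undistorted subgroups of a torsion-free toral group $V$. Then $V$ is hyperbolic relative to the non-trivial $J_i$ together with finitely many finitely generated virtually abelian subgroups.
\end{lemma}
\begin{proof}
Suppose that a conjugate $P$ of a peripheral subgroup meets $J_i$ non-trivially, and let $P_0$ be a normal abelian subgroup of finite index in $P$. Then $P_0\cap J_i\neq 1$, so malnormality gives $P_0\leq J_i$, and then $P\leq J_i$. Discard the peripheral subgroups that are conjugate into some $J_i$, and add the non-trivial $J_i$. We obtain a malnormal family of relatively quasi-convex subgroups such that each original peripheral subgroup is conjugate into a member. By \cite[Theorem~1.1]{Yang}, $V$ is hyperbolic relative to any such family.
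\end{proof}

\subsection{Cusped Actions}\label{sec:cusped}
We will need the following combination of theorems of Agol, Haglund--Wise and Minasyan.

\begin{theorem}\cite{Agol, HW, Minasyan}\label{thm:sep}
A hyperbolic group that acts properly and cocompactly on a CAT(0) cube complex is virtually torsion-free, and each double coset $AgB$ of quasi-convex subgroups $A$ and $B$ is closed in its profinite topology.
\end{theorem}

For the rest of this subsection, $\Gamma$ is a torsion-free toral group with a cusped action on $X$. Cubes of positive dimension then have trivial stabilisers. By cocompactness each vertex link $\Lk(v)$ is locally finite, and $\Gamma_v$ acts on it freely and cocompactly.

\begin{definition}
A \emph{piece} is a pair $(G,Z)$, where $Z\subseteq X$ is a non-empty convex subcomplex and $G\leq \Gamma$ preserves $Z$ and acts on it cocompactly. The piece is \emph{free} if $G$ acts freely on $Z$, in which case $Z$ is locally finite.

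If $\A$ is a set of hyperplanes, the \emph{$\A$-chambers} of $Z$ are the components of the union of the closed cubes of $Z$ that are crossed by no member of $\A$.
\end{definition}

\begin{example}\label{ex:pieces}
Let $(G,Z)$ be a piece.
\begin{enumerate}
\item The $\A$-chambers of $Z$ are disjoint convex subcomplexes. If $\A$ is $G$-invariant then $G$ permutes them, so $(\Stab_G(Z'),Z')$ is a piece for each chamber $Z'$.
\item If $\h$ is a hyperplane crossing $Z$, then $\Stab_G(\h)$ and the carrier of $\h$ in $Z$ form a piece. It is free, because an element of $\Stab_G(\h)$ that fixes a vertex of the carrier fixes the unique edge at that vertex dual to $\h$.
\end{enumerate}
\end{example}

The next lemma allows us to apply Theorem~\ref{thm:sep} in the presence of cusps; compare \cite{EG}. If $\mathcal P=\emptyset$ one simply takes $N=1$.

\begin{lemma}\label{lem:fill}
Given finitely many free pieces $(C_i,Y_i)$, there is a normal subgroup $N$ of $\Gamma$ such that:
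\begin{enumerate}
\item $\bar X=X/N$ is a CAT(0) cube complex;
\item $\bar\Gamma=\Gamma/N$ is hyperbolic and acts properly and cocompactly on $\bar X$; and
\item each $Y_i$ maps isomorphically onto a convex subcomplex of $\bar X$, so that $C_i\cap N=1$.
\end{enumerate}
\end{lemma}
\begin{proof}
For each $P\in\mathcal P$ choose a normal subgroup $P'$ of finite index, and let $N$ be the normal closure of all the $P'$. By the Dehn filling theorem \cite[Theorem~1.1]{OsinFill}, if the $P'$ avoid a certain finite set of non-trivial elements, then $N\cap P=P'$ and $\bar\Gamma$ is hyperbolic relative to the finite groups $P/P'$, hence hyperbolic.

We impose two more conditions on each vertex $v$ and each $1\neq p\in N_v$, with distances measured in the $1$-skeleton of $\Lk(v)$. First, $p$ moves every vertex of $\Lk(v)$ a distance at least $4$. Second, if $v\in Y_i$, then the finite complex $\Lk_{Y_i}(v)$ is at distance at least $2$ from its $p$-translate. By cocompactness and local finiteness of links, these conditions exclude only finitely many further elements from the $P'$. They can be met because each $P$ is residually finite.

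By the first condition the links $\Lk(v)/N_v$ of $\bar X$ are flag simplicial complexes. As $N$ is generated by elements with fixed points, $\bar X$ is simply connected, so it is CAT(0). The action of $\bar\Gamma$ is cocompact with finite stabilisers, hence proper. By the second condition $Y_i\to\bar X$ is a local isometry of CAT(0) cube complexes, and so is an embedding with convex image.
\end{proof}

A \emph{colouring} is a map from the hyperplanes of $X$ to a finite set, invariant under the acting group, such that any two distinct hyperplanes of the same colour are disjoint and have trivially intersecting stabilisers.

\begin{lemma}\label{lem:colour}
Some normal subgroup of finite index in $\Gamma$ admits a colouring.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:fill} to the carriers of orbit representatives of the hyperplanes. Then $\Stab(\h)\cap N=1$ for every $\h$. Hyperplanes of $X$ map onto hyperplanes of $\bar X$, and two hyperplanes with the same image differ by an element of $N$.

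As $\bar X$ is hyperbolic and hyperplanes are convex, there is a constant $R$ such that any two hyperplanes of $\bar X$ with infinite common stabiliser are at distance at most $R$. For a hyperplane $\bar\h$, the set of $g\in\bar\Gamma\setminus\Stab(\bar\h)$ with $d(\bar\h,g\bar\h)\leq R$ is a finite union of double cosets of the quasi-convex subgroup $\Stab(\bar\h)$. There are finitely many orbits of hyperplanes, so by Theorem~\ref{thm:sep} some torsion-free normal subgroup $\Lambda$ of finite index in $\bar\Gamma$ avoids all these sets. The $\Lambda$-orbits of hyperplanes define a colouring of $\bar X$. Let $\Gamma'$ be the preimage of $\Lambda$, and give each hyperplane of $X$ the colour of its image.

Let $\h\neq \h'$ have the same colour. They are disjoint, since their images are equal or disjoint and no hyperplane of $\bar X$ crosses itself. Suppose that $1\neq w\in\Gamma'$ stabilises both. Since $w\notin N$ their images are equal, so $\h'=x\h$ with $1\neq x\in N$. Now $w$ and $x^{-1}wx$ lie in $\Stab(\h)$ and agree modulo $N$, so they are equal. The element $w$ is not parabolic, as otherwise it would fix a vertex of $X$, and hence the projection of that vertex to the carrier of $\h$. Its centraliser is therefore infinite cyclic \cite[Theorem~4.3]{OsinElem}. Thus a non-trivial power of $x$ lies in $\Stab(\h)\cap N$, a contradiction.
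\end{proof}

The last lemma of this subsection says that a free piece can virtually be cut out by hyperplanes, up to a free splitting.

\begin{lemma}\label{lem:cutout}
Let $(C,Y)$ be a free piece with $C\neq 1$. There are a finite-index subgroup $\Gamma'\leq\Gamma$ containing $C$ and a $\Gamma'$-invariant set $\A$ of hyperplanes, none crossing $Y$, with the following property. If $U$ is the $\A$-chamber of $X$ containing $Y$, then $\Stab_{\Gamma'}(U)$ acts on a tree with trivial edge stabilisers and with $C$ as a vertex stabiliser.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:fill} to $(C,Y)$, and write $\bar C$ and $\bar Y$ for the images. The subgroup $\bar C$ is quasi-convex. Call a hyperplane of $\bar X$ a \emph{frontier} hyperplane if it is dual to an edge with exactly one endpoint in $\bar Y$. By convexity, no frontier hyperplane crosses $\bar Y$. There are finitely many $\bar C$-orbits of frontier hyperplanes, with representatives $\bar\h_1,\dots,\bar\h_r$, and finitely many $\bar C$-orbits of hyperplanes crossing $\bar Y$. Hence
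\[E=\big(\Stab_{\bar\Gamma}(\bar Y)\setminus\bar C\big)\cup\bigcup_{j=1}^r\{g\in\bar\Gamma : g\bar\h_j\text{ crosses }\bar Y\}\]
is a finite union of sets of the form $\bar Cg$ or $\bar Cg\Stab(\bar\h_j)$, and $1\notin E$. By Theorem~\ref{thm:sep}, $E$ is disjoint from a normal subgroup $\Lambda$ of finite index. Since $\bar CE=E$, it is also disjoint from $\bar\Gamma'=\bar C\Lambda$.

Let $\bar\A$ be the set of $\bar\Gamma'$-translates of frontier hyperplanes. None of them crosses $\bar Y$, so $\bar Y$ is an $\bar\A$-chamber, and its stabiliser in $\bar\Gamma'$ is $\bar C$. Let $\Gamma'$ and $\A$ be the preimages of $\bar\Gamma'$ and $\bar\A$. Then $U$ is a component of $NY$, and $C\leq \Stab_{\Gamma'}(U)\leq CN$.

Since $Y$ embeds in $\bar X$ and $N$ acts freely on edges, the translates $xY$ for distinct $x\in N$ share no edge. As $C\neq1$ the complex $Y$ has an edge, so its stabiliser in $CN$ is $C$. Form the bipartite incidence graph between the vertices of $U$ and the translates $xY\subseteq U$. The translates are contractible and meet only in vertices, so this graph is homotopy equivalent to $U$, and is therefore a tree. Its edge stabilisers are trivial because $C$ acts freely on $Y$.
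\end{proof}

\subsection{The Dunwoody--Sageev Resolution}
We need the resolution of \cite[Lemma~2.2]{DS} for groups of type $\FP_2$, and with a prescribed elliptic set. The observation that homological finite presentation suffices goes back to \cite{BS}. We include the proof for convenience.

\begin{theorem}\label{thm:DS}
Let $H$ be a group of type $\FP_2$ acting without inversions on a tree $T$, let $w$ be a vertex, and let $F\subseteq H_w$ be finite. Then there are a cocompact $H$-tree $S$ with finitely generated edge stabilisers, an equivariant map $p\colon S\to T$ sending vertices to vertices and edges to edges, and a vertex $s\in p^{-1}(w)$ fixed by $F$.
\end{theorem}
\begin{proof}
Take the Cayley graph of $H$ for a finite generating set containing $F$. Since $H$ is of type $\FP_2$, we may attach finitely many free orbits of $2$-cells to obtain a complex $K$ with $H_1(K;\Bbbk)=0$. Send each vertex $h$ to $hw$ and each edge to a geodesic in $T$. The boundary of a $2$-cell maps to a closed path in a tree, which can be reduced to a point by cancelling backtracks. We can therefore extend the map equivariantly so that, in each $2$-cell, the preimage of the set of midpoints of edges of $T$ is a finite union of disjoint properly embedded arcs.

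Call the components of this preimage in $K$ \emph{tracks}. Let $S$ be the dual graph, with an edge for each track and a vertex for each complementary region. It is connected and cocompact, and maps equivariantly to $T$. Every loop in $S$ lifts to $K$, so $H_1(S;\Bbbk)=0$ and $S$ is a tree. The stabiliser of a track acts freely and cocompactly on a connected graph, so is finitely generated. Finally, the edges labelled by $F$ meet no track, so $F$ fixes the region $s$ containing the identity.
\end{proof}

\begin{lemma}\cite[Proposition~2.13]{Bieri}\label{lem:bieri}
If a group of type $\FP_2$ acts cocompactly and without inversions on a tree, with edge stabilisers of type $\FP_2$, then the vertex stabilisers are of type $\FP_2$.
\end{lemma}

\section{Splittings with Coherent Edge Stabilisers}

If $H\leq\Gamma$ is distorted, then its intersection with a hyperplane stabiliser may be infinitely generated. We first introduce the local property that will take the place of quasi-convexity for such intersections.

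\subsection{Approximable Subgroups}

\begin{definition}
A subgroup $K$ of a toral group $H$ is \emph{approximable} in $H$ if every finite subset of $K$ lies in a subgroup $J\leq K$ that is undistorted in $H$ and malnormal in $K$.
\end{definition}

\begin{example}
An undistorted subgroup $K$ is approximable, as we may take $J=K$. Every subgroup $K$ of a finitely generated free group is approximable, as we may take $J$ to be a finitely generated free factor of $K$.
\end{example}

\begin{lemma}\label{lem:approx}
Let $H$ be a torsion-free toral group.
\begin{enumerate}
\item Let $K_2\leq K_1\leq H$. Suppose that $K_1$ is approximable in $H$, and that $J\cap K_2$ is approximable in $J$ for every toral subgroup $J\leq K_1$. Then $K_2$ is approximable in $H$.
\item Let $H'$ be normal of finite index in $H$, and let $K\leq H$. If $K'=K\cap H'$ is approximable in $H'$, then $K$ is approximable in $H$.
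\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $F\subseteq K_2$ be finite. Choose $J_1\leq K_1$ containing $F$, undistorted in $H$ and malnormal in $K_1$. It is toral by Lemma~\ref{lem:toral}(3). Choose $J_2\leq J_1\cap K_2$ containing $F$, undistorted in $J_1$ and malnormal in $J_1\cap K_2$. Then $J_2$ is undistorted in $H$. If $g\in K_2$ and $gJ_2g^{-1}\cap J_2\neq1$, then $g\in J_1\cap K_2$, and hence $g\in J_2$.

(2) Any finite subset of $K$ lies in a finitely generated subgroup $L\leq K$ with $K'L=K$. The group $L'=L\cap K'$ is finitely generated, so it lies in some $J'\leq K'$ that is undistorted in $H$ and malnormal in $K'$. The subgroup $J'$ has finitely many $L$-conjugates. Their intersection $J''$ is undistorted by Lemma~\ref{lem:toral}(3), is malnormal in $K'$, contains $L'$, and is normalised by $L$. So $J=LJ''$ contains $J''$ with finite index, and is undistorted.

Suppose that $g\in K$ and $gJg^{-1}\cap J\neq 1$, and write $g=g'l$ with $g'\in K'$ and $l\in L$. As $H$ is torsion-free, $g'J''g'^{-1}\cap J''\neq1$. Thus $g'\in J''$ and $g\in J$.
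\end{proof}

The next proposition is the heart of the paper. It produces approximable subgroups as well as using them, which is what makes an induction possible.

\begin{proposition}\label{prop:key}
Let $H$ be a torsion-free group of type $\FP_2$ acting on a tree $T$, and preserving its bipartition into black and white vertices. Suppose that:
\begin{enumerate}[(i)]
\item distinct edges at a black vertex have trivially intersecting stabilisers;
\item the edge stabilisers are coherent;
\item every subgroup of type $\FP_2$ of a vertex stabiliser is toral; and
\item if $V\leq H$ is of type $\FP_2$ and fixes a black vertex, then $V\cap H_e$ is approximable in $V$ for every edge $e$ at that vertex.
\end{enumerate}
Then $H$ is toral, and the stabiliser of each white vertex is approximable in $H$.
\end{proposition}
\begin{proof}
Let $w$ be a white vertex and let $F\subseteq H_w$ be finite. Take $p\colon S\to T$ and $s$ as in Theorem~\ref{thm:DS}, and pull the bipartition back to $S$. The edge stabilisers of $S$ are finitely presented by (ii), so the vertex stabilisers are of type $\FP_2$ by Lemma~\ref{lem:bieri}, and are toral by (iii).

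\smallskip\noindent\emph{Choosing the folds.} Let $b$ be a representative of an orbit of black vertices of $S$, and put $V=H_b$. The edges at $b$ fall into finitely many $V$-orbits. Let $e_1,\dots,e_r$ represent the $V$-orbits of their images in $T$, and put $K_i=V\cap H_{e_i}$. The edges at $b$ that map to $e_i$ fall into finitely many $K_i$-orbits, with representatives $f_{i1},\dots,f_{im_i}$. By (iv) there is a subgroup $J_i\leq K_i$, undistorted in $V$ and malnormal in $K_i$, that contains all of the finitely generated groups $H_{f_{ij}}$.

The family $J_1,\dots,J_r$ is malnormal in $V$. Indeed, if $vJ_iv^{-1}\cap J_j\neq1$ then $ve_i=e_j$ by (i), so $i=j$ and $v\in K_i$, and hence $v\in J_i$.

Put $B_i=J_i\{f_{i1},\dots,f_{im_i}\}$, and call the sets $vB_i$, for $v\in V$, \emph{blocks}. They cover the edges at $b$. If $vB_i$ meets $B_{i'}$, then $i=i'$ and $v\in K_i$, so $vxf_{ij}=yf_{ij}$ for some $j$ and some $x,y\in J_i$. As $H_{f_{ij}}\leq J_i$, it follows that $v\in J_i$. Thus the blocks partition the edges at $b$, and $B_i$ has stabiliser $J_i$. Define blocks at the other black vertices by equivariance.

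\smallskip\noindent\emph{Folding.} For each block $B$, at a black vertex $b$ say, delete the edges of $B$ and insert a new vertex joined to $b$ and to the white endpoints of these edges. The result is a tree, because the star of each black vertex has been replaced by a tree meeting the rest of $S$ in the same vertices. Now collapse every edge that is not incident to a black vertex.

We obtain a cocompact bipartite $H$-tree $S'$ through which $p$ factors. It has the same black vertices as $S$, and its edges at $b$ are identified $V$-equivariantly with $\bigsqcup_iV/J_i$. Its edge stabilisers are finitely generated, so as before its vertex stabilisers are toral. We make no claim that the edge stabilisers are undistorted in the white vertex stabilisers.

\smallskip\noindent\emph{Combining.} This step is a case of Dahmani's combination theorem \cite{DahComb}, which is quick to check directly. By Lemma~\ref{lem:peripheral}, coning off the cosets of the $J_i$ and of finitely many virtually abelian subgroups in a Cayley graph of $V$ gives a fine hyperbolic graph $\Theta_b$. (A trivial $J_i$ only contributes pendant edges.) Place copies of these graphs equivariantly at the black vertices of $S'$. Each edge of $S'$ corresponds to a cone vertex $vJ_i$ in one of the copies; identify that cone vertex with the white endpoint of the edge.

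In the resulting connected graph $\Theta$ the copies are glued at single vertices in the pattern of a tree, and they have finitely many isomorphism types. Hence $\Theta$ is fine and hyperbolic. The group $H$ acts on $\Theta$ with trivial edge stabilisers and finitely many orbits of edges. Each vertex stabiliser is finitely generated and virtually abelian, or is the stabiliser of a white vertex of $S'$. By Lemma~\ref{lem:toral}(2), $H$ is toral and the white vertex stabilisers of $S'$ are undistorted in $H$.

Finally, let $J$ be the stabiliser of the image $s'$ of $s$ in $S'$, so that $F\subseteq J\leq H_w$. If $h\in H\setminus J$, then the path from $s'$ to $hs'$ contains two distinct edges at a black vertex, so $hJh^{-1}\cap J=1$. Thus $J$ is undistorted and malnormal, and $H_w$ is approximable.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:mainintro}}
We prove the following strengthening of the torsion-free case.

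\begin{theorem}\label{thm:main}
Let $\Gamma$ be a torsion-free toral group with a cusped action on $X$ whose hyperplane stabilisers are coherent. Let $(G,Z)$ be a piece, and let $H\leq G$ be of type $\FP_2$. Then:
\begin{enumerate}[(A)]
\item $H$ is toral; and
\item $H\cap C$ is approximable in $H$ for each free piece $(C,Y)$ with $C\leq G$ and $Y\subseteq Z$.
\end{enumerate}
\end{theorem}
\begin{proof}
By Lemmas~\ref{lem:toral}(1) and~\ref{lem:approx}(2) we may replace $\Gamma$ by a normal subgroup of finite index, and $G$, $H$ and $C$ by their intersections with it. So by Lemma~\ref{lem:colour} we may assume that there is a colouring, with colours $1,\dots,n$.

We induct on the number of colours of hyperplanes that cross $Z$. If there are none, then $Z$ is a vertex, $G$ is finitely generated and virtually abelian, and $C=1$, so (A) and (B) hold. Assume that some hyperplane crosses $Z$.

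We will apply Proposition~\ref{prop:key} twice, both times in the following situation. Let $(G',Z')$ be a piece, and let $\mathcal B$ be a $G'$-invariant set of hyperplanes of a single colour $c$ that cross $Z'$. The dual tree has the $\mathcal B$-chambers of $Z'$ as vertices and $\mathcal B$ as edges, and we may declare any chosen chamber to be white. The subgroup $G^+\leq G'$ preserving the bipartition has index at most two, and contains all chamber stabilisers. If $L\leq G'$ is of type $\FP_2$, then the action of $L\cap G^+$ satisfies (i) by the definition of a colouring, and (ii) by hypothesis. The conclusions of the proposition for $L\cap G^+$ imply the same conclusions for $L$. To check (iv) we will use the following consequence of Example~\ref{ex:pieces}(2).
\begin{itemize}
\item[$(*)$] For $\h\in\mathcal B$, the group $\Stab_{G^+}(\h)$ and either side of the carrier of $\h$ in $Z'$ form a free piece. This side lies in the corresponding adjacent chamber, and no hyperplane of colour $c$ crosses it.
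\end{itemize}
Each step below is proved for all subgroups $H\leq G$ of type $\FP_2$ before we pass to the next.

\smallskip\noindent\emph{Step 1: (A) holds.} Let $c$ be any colour that crosses $Z$, and let $\mathcal B_c$ be the set of all hyperplanes of colour $c$ crossing $Z$. Each $\mathcal B_c$-chamber $Z'$ of $Z$ gives a piece $(\Stab_G(Z'),Z')$ that is crossed by fewer colours. By induction, (A) gives hypothesis (iii) for the dual tree, while (B) and $(*)$ give hypothesis (iv). Proposition~\ref{prop:key} shows that $H$ is toral. It also shows that $H\cap\Stab_G(Z')$ is approximable in $H$, for every such $c$ and $Z'$.

\smallskip\noindent\emph{Step 2: (B) holds if some colour $c$ crosses $Z$ but not $Y$.} In this case $Y$ lies in a $\mathcal B_c$-chamber $Z'$, and so $C\leq \Stab_G(Z')$. The subgroup $K_1=H\cap\Stab_G(Z')$ is approximable in $H$ by Step~1. By induction, $J\cap C$ is approximable in $J$ for every toral $J\leq K_1$. Now apply Lemma~\ref{lem:approx}(1).

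\smallskip\noindent\emph{Step 3: (B) holds in general.} We may assume that $C\neq1$. Take $\Gamma'$, $\A$ and $U$ as in Lemma~\ref{lem:cutout}. We cut along $\A$ one colour at a time. Put $(G_0,Z_0)=(G\cap\Gamma',Z)$. For $1\leq i\leq n$, let $\A_i$ be the set of members of $\A$ of colour $i$ that cross $Z_{i-1}$, let $Z_i$ be the $\A_i$-chamber of $Z_{i-1}$ containing $Y$, and put $G_i=\Stab_{G_{i-1}}(Z_i)$. Each $(G_i,Z_i)$ is a piece, and $C\leq G_i$.

We claim that $L\cap G_i$ is approximable in $L$ for every $L\leq G_{i-1}$ of type $\FP_2$. This is trivial if $\A_i$ is empty. Otherwise, apply Proposition~\ref{prop:key} to the tree dual to $\A_i$ in $Z_{i-1}$, with $Z_i$ white. These chambers may be crossed by as many colours as $Z$, so the inductive hypothesis is not available. However, (iii) holds by Step~1, and (iv) holds by Step~2 and $(*)$, since colour $i$ crosses $Z$. This proves the claim.

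The subgroup $H\cap G_0$ has finite index in $H$, so is approximable. By the claim and Lemma~\ref{lem:approx}(1), so are $H\cap G_1,\dots,H\cap G_n$ in turn. No member of $\A$ crosses $Z_n$, so $Z_n\subseteq U$ and $G_n\leq\Stab_{\Gamma'}(U)$. For any toral $J\leq G_n$, Lemma~\ref{lem:cutout} now shows that $J\cap C$ is a free factor of $J$. It is therefore undistorted, and so approximable, in $J$. A last application of Lemma~\ref{lem:approx}(1) shows that $H\cap C$ is approximable in $H$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mainintro}]
For part b, pass to a torsion-free subgroup $\Gamma'$ of finite index, whose action is again cusped. Apply Theorem~\ref{thm:main}(A) to the piece $(\Gamma',X)$ and the subgroup $H\cap\Gamma'$, and then use Lemma~\ref{lem:toral}(1). In part a the action is cusped with $\mathcal P=\emptyset$, and $\Gamma$ is virtually torsion-free by Theorem~\ref{thm:sep}. So $H$ is toral by part b. It contains no $\Z^2$, and is therefore hyperbolic.
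\end{proof}

\subsection{Application to Hyperbolic $4$-Manifolds}
Let $\Gamma$ be a lattice in $\Isom(\Hy^4)$. A \emph{closed wall} is a totally geodesic copy of $\Hy^3$ whose stabiliser in $\Gamma$ acts on it cocompactly. The next lemma adapts the cubulation of \cite{BHW} so as to allow cusps, in the spirit of \cite{EG}.

\begin{lemma}\label{lem:cubulate}
Let $\Gamma$ be torsion-free, and let $\W$ be a union of finitely many orbits of closed walls such that every geodesic line crosses some member of $\W$ transversally. Then the action of $\Gamma$ on the cube complex $X$ dual to $\W$ is cusped, and its hyperplane stabilisers are coherent.
\end{lemma}
\begin{proof}
The family $\W$ is locally finite, so Sageev's dual complex $X$ is defined \cite{Sageev}. Its hyperplanes correspond equivariantly to the walls. Their stabilisers are closed $3$-manifold groups, and are coherent by \cite{Scott}.

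There is a constant $R$ such that, for any finite family of pairwise intersecting walls, some point lies within $R$ of all of them. (Fix a base point, take the wall of the family furthest from it, and take the point of that wall nearest to the base point. Thinness of triangles gives the bound.) The set of points within $R$ of a wall is $\Gamma$-cocompact. By local finiteness, pairwise intersecting families have bounded size and fall into finitely many orbits. The maximal such families correspond to the maximal cubes of $X$, so the action is cocompact.

Let $g$ be loxodromic. Its axis crosses some wall $W$ transversally, and so crosses all of the distinct walls $g^jW$. Hence $g$ has unbounded orbits in $X$. Every non-trivial element of a wall stabiliser is loxodromic, so edge stabilisers are trivial. It follows that a non-trivial element fixes at most one vertex, since two vertices are joined by only finitely many combinatorial geodesics.

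Each maximal parabolic subgroup preserves a horoball disjoint from all walls, so it fixes a vertex of $X$. Conversely, a non-trivial vertex stabiliser $\Gamma_v$ has no loxodromic elements, so lies in a maximal parabolic subgroup $P$. The vertex fixed by $P$ must be $v$, so $\Gamma_v=P$. As $\Gamma$ is hyperbolic relative to its maximal parabolic subgroups, which are virtually $\Z^3$, the action is cusped.
\end{proof}

Arithmetic lattices in dimension four have many closed walls, even when they are not cocompact. This is a standard calculation with quadratic forms.

\begin{lemma}\label{lem:dense}
If $\Gamma\leq\Isom(\Hy^4)$ is an arithmetic lattice, then the closed walls are dense in the space of totally geodesic hyperplanes of $\Hy^4$.
\end{lemma}
\begin{proof}
Since the dimension is even, $\Gamma$ is commensurable, up to conjugacy, with the integral orthogonal group of a quadratic form $q$ over a totally real field $K$. Here $q$ has signature $(4,1)$ and its other Galois conjugates are definite. If $v\in K^5$ has $q(v)>0$ and $v^\perp$ is anisotropic over $K$, then $v^\perp$ defines a closed wall; see \cite[Sections~5.3, 5.5 and~6.4]{Morris}. When $K\neq\Q$ the form $q$ is anisotropic, and we are done.

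Let $K=\Q$, and scale $q$ by a positive rational so that its discriminant is $-1$. We use the classification of forms in \cite[Chapter~IV]{Serre}. The form $q_0=\langle1,1,-1,-1,-1\rangle$ has the same discriminant as $q$, but a different Hasse invariant over $\R$. By the product formula, their Hasse invariants also differ at some prime $p$. Over $\Q_p$ there are just two forms of rank five and discriminant $-1$. One is $q_0$, which has a totally isotropic plane. The other is $a\perp\langle-1\rangle$, where $a$ is the anisotropic form of rank four, since this form has no such plane.

So $q\cong a\perp\langle -1\rangle$ over $\Q_p$. By Witt's theorem, $v^\perp$ is anisotropic for every $v$ in the non-empty open subset of $\Q_p^5$ on which $-q(v)$ is a non-zero square. The lemma follows because $\Q^5$ is dense in $\R^5\times\Q_p^5$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:arith}]
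By Selberg's lemma and Lemma~\ref{lem:toral}(1) we may assume that $\Gamma$ is torsion-free. Choose an invariant family of disjoint open horoballs, possibly empty, with cocompact complement. Every geodesic line meets this complement, so some compact set of lines meets every $\Gamma$-orbit of lines. Crossing a given wall transversally is an open condition. By Lemma~\ref{lem:dense} and compactness, there is a family $\W$ as in Lemma~\ref{lem:cubulate}, and so $H$ is toral by Theorem~\ref{thm:mainintro}.

If $\Gamma$ is cocompact then $H$ contains no $\Z^2$, so is hyperbolic. The finiteness statements follow from Lemma~\ref{lem:toral}(4). Finally, a cusp of rank at least two gives a parabolic subgroup $\Z^2\leq H$. This lies in a conjugate of one of the finitely many peripheral subgroups of $H$, which is virtually abelian and so has the same unique fixed point at infinity. There are therefore finitely many $H$-orbits of such points.
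\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:others}]
None of these groups contains $\Z^2$, so it is enough to show that subgroups of type $\FP_2$ are toral.

(a) The mirrors form a locally finite invariant family, so they are closed walls and fall into finitely many orbits. They cut $\Hy^4$ into compact polytopes, so every line crosses one transversally. Apply Lemma~\ref{lem:cubulate} and Theorem~\ref{thm:mainintro} to a torsion-free subgroup of finite index, and use Lemma~\ref{lem:toral}(1).

(b) The hyperplane stabilisers are closed $3$-manifold groups, so Theorem~\ref{thm:mainintro} applies.

(c) Let $T$ be the tree dual to the lifts of $\Sigma$, and let $H\leq\pi_1(M)$ be of type $\FP_2$. We may assume that $H$ preserves the bipartition of $T$, and we check the hypotheses of Proposition~\ref{prop:key}. The axis of a non-trivial element stabilising two lifts would lie in both, so (i) holds. Hypothesis (ii) is Scott's theorem, and (iii) is Corollary~\ref{cor:arith}.

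For (iv), let $V$ fix a vertex of $T$, let $\Gamma$ be a torsion-free arithmetic lattice containing the stabiliser of this vertex in $\pi_1(M)$, and let $W$ be an adjacent lift of $\Sigma$. Then $W$ is a closed wall for $\Gamma$, so we may add its orbit to the family $\W$ used in the proof of Corollary~\ref{cor:arith}. The group $\Stab_\Gamma(W)$ and the carrier of the corresponding hyperplane form a free piece. By Theorem~\ref{thm:main}(B), $V\cap\Stab_\Gamma(W)$ is approximable in $V$, as required.
\end{proof}

\subsection{Relaxing the Conditions on the Lattice}\label{sec:general}
When there are no walls we have no splitting to resolve, and we obtain finiteness properties only. We show that the third $L^2$-homology vanishes. The passage from this to finite generation, in the last paragraph of the proof, is the argument of \cite{JZL}.

We use one analytic fact: \emph{if $u$ is a smooth function on $\Hy^4$ with $du\in L^2$, then $u-c\in L^2$ for some constant $c$.} Indeed, $\Hy^4$ has no non-zero $L^2$ harmonic $1$-forms \cite{Dodziuk}, so by the Hodge decomposition $du$ is an $L^2$-limit of forms $du_j$ with $u_j$ compactly supported. McKean's inequality $\|d\varphi\|_2\geq\frac32\|\varphi\|_2$ for compactly supported $\varphi$ \cite{McKean} shows that the $u_j$ converge in $L^2$, and their limit differs from $u$ by a constant.

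A finitely presented group of type $\FP_\infty(\Z)$ is of type $\mathrm F_\infty$ \cite[Chapter~VIII]{Brown}, so the following implies Theorem~\ref{thm:generalintro}.

\begin{theorem}
Every discrete subgroup $H\leq\Isom(\Hy^4)$ of type $\FP_2(\Z)$ is of type $\FP_\infty(\Z)$.
\end{theorem}
\begin{proof}
Both properties are invariant under commensurability. As a finitely generated subgroup of $\mathrm{GL}_5(\R)$, the group $H$ embeds in $\mathrm{GL}_5(\Z_p)$ for some odd prime $p$ \cite{Cassels}. We may therefore assume that $H$ preserves orientation and lies in the kernel of reduction modulo $p$. Then $H$ is torsion-free and satisfies the Atiyah conjecture over $\Q$, by a theorem of Farkas and Linnell \cite{FL}. Consequently there is a division ring $D\supseteq\Z H$ such that the rank over $D$ of any finite matrix over $\Z H$ equals its von Neumann rank; see \cite{FL} and \cite[Chapter~10]{Luck}.

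Let $M=\Hy^4/H$. If $M$ is compact there is nothing to prove, so assume that it is not. Then $H$ has cohomological dimension at most three. Triangulate $M$ smoothly, and lift the triangulation to $\Hy^4$. The manifold $M$ is exhausted by finite subcomplexes $K$ such that no component of $M\setminus K$ is relatively compact. Fix such a $K$, and let $\tilde K$ be its preimage in $\Hy^4$.

\begin{claim}
Every $\ell^2$ $3$-cycle $z$ in $\tilde K$ is the boundary of an $\ell^2$ $4$-chain in $\tilde K$.
\end{claim}

The third locally finite homology of $\R^4$ vanishes, so $z=\partial f$ for some locally finite $4$-chain $f$. Orient the $4$-simplices coherently and regard $f$ as a piecewise constant function on $\Hy^4$. Its jump across a $3$-simplex $\sigma$ is $\pm z(\sigma)$, so it is constant on each component of $\Hy^4\setminus\tilde K$.

Let $s(x)$ be the sum of $|z(\sigma)|$ over the $3$-simplices $\sigma$ that meet the unit ball $B(x,1)$. Since $K$ is finite, a unit ball meets boundedly many simplices of $\tilde K$, and these have bounded diameter. Hence $s\in L^2(\Hy^4)$. The oscillation of $f$ on $B(x,1)$ is at most $s(x)$. So if $u(x)$ is the average of $f$ against a fixed smooth radial probability density supported in $B(x,1)$, then $|u-f|$ and $|du|$ are bounded by a constant multiple of $s$. By the analytic fact above, $f-c\in L^2$ for some constant $c$. Constant chains are cycles, so we may assume that $f\in L^2$.

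Each component of $\Hy^4\setminus\tilde K$ covers an unbounded component of $M\setminus K$, so it contains arbitrarily large balls. Therefore $f$ vanishes on it, and $f$ is supported on $\tilde K$. The volumes of the $4$-simplices of $\tilde K$ are bounded below, so $f$ is an $\ell^2$-chain. This proves the claim.

By the claim, the von Neumann ranks of the boundary maps $\partial_4$ and $\partial_3$ of $\tilde K$ sum to the number of $3$-simplices of $K$. The same then holds for their ranks over $D$, so $H_3(K;D)=0$. Passing to the direct limit over $K$ gives $H_3(H;D)=0$.

Now take an exact sequence of $\Z H$-modules
\[0\to P\to F_2\to F_1\to F_0\to\Z\to0\]
with each $F_i$ free of finite rank. The module $P$ is projective, by the bound on cohomological dimension. The kernel of $D\otimes_{\Z H}P\to D\otimes_{\Z H}F_2$ is $H_3(H;D)=0$, so $D\otimes_{\Z H}P$ has finite dimension. Write $P$ as a direct summand of a free module $\bigoplus_I\Z H$. The finite-dimensional subspace $D\otimes_{\Z H}P$ of $\bigoplus_ID$ lies in $\bigoplus_{I_0}D$ for some finite $I_0\subseteq I$. As $\Z H$ embeds in $D$, the module $P$ lies in $\bigoplus_{I_0}\Z H$, and is a retract of it. So $P$ is finitely generated, and $H$ is of type $\FP_\infty(\Z)$.
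\end{proof}

This argument gives no control on the Dehn function of $H$, and does not show that subgroups of type $\FP_2$ are finitely presented. For both of these we needed the resolution. We end with the question that this leaves open.

\begin{question}\label{Q:last}
Is every finitely presented subgroup of every lattice in $\Isom(\Hy^4)$ toral?
\end{question}

\end{document}
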